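\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,geometry}
\numberwithin{equation}{section}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathcal{H}^1}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spt}{\operatorname{spt}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}

\begin{document}
\title[Kernels with one zero line]{Singular integral operators with one zero line characterize uniform rectifiability}
\author{Claude}
\date{Autonomous unpublished manuscript}

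\begin{abstract}
Let $K$ be a smooth real odd kernel in the plane, homogeneous of degree $-1$. The theorems which deduce rectifiability from the $L^2$-boundedness of the associated operator rest on the positivity of Menger curvature or of similar permutations, and they concern special kernels and their perturbations. We replace this positivity by a condition on the zeros of $K$. If $K$ vanishes on only one line, and to first order there, then the operator is bounded with respect to an Ahlfors--David regular measure if and only if the measure is uniformly rectifiable. Boundedness also implies rectifiability for sets of finite length and positive lower density. This applies to $(\Re z)^3/|z|^4+t\Re z/|z|^2$ for all $t<-1$, while at $t=-1$ the second statement is false by an example of Huovinen.
\end{abstract}
\maketitle

\section{Introduction}

By a \emph{kernel} we mean a real function $K\in C^\infty(\C\setminus\{0\})$ which is odd and homogeneous of degree $-1$. Given a Radon measure $\mu$, put
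$$
T_{K,\varepsilon}f(z)=\int_{|z-w|>\varepsilon}K(z-w)f(w)\,d\mu(w).
$$
We call $T_K$ \emph{$L^2(\mu)$-bounded} if these operators are bounded on $L^2(\mu)$ uniformly in $\varepsilon>0$.

A set is \emph{rectifiable} if countably many Lipschitz graphs cover $\HH$-almost all of it, and \emph{purely unrectifiable} if it has no rectifiable subset of positive length. A measure $\mu$ has \emph{linear growth} if $\mu(B(z,r))\le Cr$ for all discs. It is \emph{Ahlfors--David regular} (\emph{AD-regular}) if
\begin{equation}\label{AD}
C_0^{-1}r\le\mu(B(z,r))\le C_0r,\qquad z\in\spt\mu,\quad 0<r\le\diam(\spt\mu),
\end{equation}
and \emph{uniformly rectifiable} if, in addition, $\spt\mu$ lies in an AD-regular curve.

David \cite{D} proved that $T_K$ is $L^2(\mu)$-bounded for every kernel $K$ when $\mu$ is uniformly rectifiable, in particular when $\mu$ is AD-regular and has big pieces of Lipschitz graphs. David and Semmes \cite{DS1} showed that the boundedness of all odd singular integrals implies uniform rectifiability. This leaves the question of which \emph{single} operators have the same effect.

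For the Cauchy kernel, and for its real part, the answer was given by Mattila, Melnikov and Verdera \cite{MMV} for AD-regular measures and by David and L\'eger \cite{L} for all sets of finite length. Both proofs depend on the sign of the permutations
$$
p_K(z_1,z_2,z_3)=\sum_{i=1}^3\ \prod_{j\ne i}K(z_i-z_j),
$$
which for $K(z)=\Re z/|z|^2$ are a multiple of the squared Menger curvature. Chousionis, Mateu, Prat and Tolsa \cite{CMPT} found that $p_K\ge0$ also for $\kappa_n(z)=(\Re z)^{2n-1}/|z|^{2n}$. Chunaev \cite{C} did the same for $\kappa_N+t\kappa_n$ with $t$ outside an explicit interval, and showed that the permutations change sign for some of the other $t$. The best studied family is
$$
k_t(z)=\frac{(\Re z)^3}{|z|^4}+t\,\frac{\Re z}{|z|^2},\qquad t\in\mathbb R.
$$
Its permutations change sign exactly when $-2<t<0$. Chunaev, Mateu and Tolsa reached two parts of this interval by perturbation.

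\begin{theoremA}[\cite{CMPT,C,CMT1,CMT2}]\label{thA}
There is $t_0>0$ such that the following holds for $t\notin[-\sqrt2,-t_0]$. If $0<\HH(E)<\infty$ and $T_{k_t}$ is $L^2(\HH\lfloor E)$-bounded, then $E$ is rectifiable. If $\mu$ is AD-regular and $T_{k_t}$ is $L^2(\mu)$-bounded, then $\mu$ is uniformly rectifiable.
\end{theoremA}

Some restriction on $t$ is necessary, by results of Huovinen and of Jaye and Nazarov.

\begin{theoremA}[\cite{H,JN1}]\label{thB}
For $t=-1$ and for $t=-3/4$ there is a purely unrectifiable set $E$ with $0<\HH(E)<\infty$ such that $T_{k_t}$ is $L^2(\HH\lfloor E)$-bounded. For $t=-1$ it can be taken inside an AD-regular set (see also \cite{Ma}).
\end{theoremA}

It is noted in \cite{CMT2} that $k_t$ has one zero line if $t<-1$ or $t\ge0$, two if $t=-1$, and three if $-1<t<0$. By Theorems~\ref{thA} and~\ref{thB}, three zero lines are compatible with either behaviour. The case of one zero line was left undecided there, even for $k_t$. In this paper we decide it for AD-regular measures and for all kernels whose zero is simple. No permutations are used.

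\section{Main results}

We say that a kernel $K$ has \emph{one simple zero line} if its zeros form a single line through the origin and $\nabla K$ does not vanish on that line. After a rotation this means that
\begin{equation}\label{form}
K(z)=a(z)\,\frac{\Re z}{|z|^2},
\end{equation}
where $a$ is an \emph{arbitrary} smooth positive even function, homogeneous of degree $0$.

\begin{theorem}\label{th1}
Let $K$ have one simple zero line and let $\mu$ be AD-regular. Then $T_K$ is $L^2(\mu)$-bounded if and only if $\mu$ is uniformly rectifiable.
\end{theorem}

\begin{theorem}\label{th2}
Let $K$ have one simple zero line. Let $E\subset\C$ be a Borel set with $0<\HH(E)<\infty$ and
$$
\liminf_{r\to0}\frac{\HH(E\cap B(z,r))}{r}>0\qquad\text{for $\HH$-a.e. }z\in E.
$$
If $T_K$ is $L^2(\HH\lfloor E)$-bounded, then $E$ is rectifiable.
\end{theorem}

\begin{remark}
Both theorems apply to $k_t$ for all $t\notin[-1,0]$. The endpoint $-1$ is sharp in Theorem~\ref{th2}, since a subset of an AD-regular set has positive lower density almost everywhere. Thus that theorem fails if $a$ in \eqref{form} is only assumed to be non-negative. On the other hand, the first part of Theorem~\ref{thA} needs no lower density, whereas our proof does.
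\end{remark}

\begin{remark}
The proof starts from the fact that $K(z-w)$ is a positive symmetric weight times $\Re z-\Re w$. So the boundedness of $T_K$ says that the function $\Re z$ is almost harmonic, at most scales, for a non-local Dirichlet form on $\spt\mu$. This gives a dichotomy (Lemma~\ref{side}): from a point of $\spt\mu$ either one can move to the right, or the support is flat and vertical at a nearby scale. Repeated moves to the right trace a curve. The main step is to show that a flat vertical piece also contains a large part of a curve (Proposition~\ref{pr1}).

The difficulty is that one scalar equation cannot control both the slope and the density of $\mu$, and oscillations of the density may bend the support. The bending, however, is proportional to the angle with the zero line (Lemma~\ref{decay}). A piece which starts very close to the vertical must therefore spend a definite amount of oscillation at each doubling of its slope, and only a bounded amount is available.
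\end{remark}

\begin{remark}
Several tools come from earlier work. Flattening by means of an equation for the normal coordinate goes back, for singular integrals, to Nazarov, Tolsa and Volberg \cite{NTV1}; we carry it out by a compactness argument in the style of De Giorgi. Our oscillation coefficients are a variant of those of Jaye and Nazarov \cite{JN2}. Step~1 of Lemma~\ref{decay} is a case of the rigidity of reflectionless measures, cf.\ \cite{MPV,JN2}. The estimate of the set where the slope becomes large is modelled on \cite{DS1,L}. Theorem~\ref{th2} is reduced to Theorem~\ref{th1} by an idea of Pajot, as in \cite{NTV2}. A solution of the David--Semmes problem for the Riesz kernel in higher codimension was recently announced in \cite{O}; we do not use it.
\end{remark}

\section{Auxiliary results}

From now on $\mu$ satisfies \eqref{AD} and $E=\spt\mu$, except in the proof of Theorem~\ref{th2}. We write $x,y$ for the functions $\Re,\Im$. The kernel $K$ is as in \eqref{form}, and
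$$
q(z)=\frac{a(z)}{|z|^2}\approx|z|^{-2},\qquad K=xq,\qquad K^*:=yq .
$$
We do not assume that $T_{K^*}$ is bounded. Implicit constants may depend on $C_0$, on the kernels, and on the norms of operators assumed to be bounded.

For a disc $B$ put
$$
\EE_B(\varphi)=\iint_{B\times B}\frac{|\varphi(z)-\varphi(w)|^2}{|z-w|^2}\,d\mu(z)\,d\mu(w),\qquad \EE=\EE_\C .
$$
Let $B$ have radius $r$, and let it be centred on $E$ or satisfy $\mu(B)\gtrsim r$. Writing the variance as a double integral, we get for the $\mu$-mean $\varphi_B$
\begin{equation}\label{poinc}
\int_B|\varphi-\varphi_B|^2\,d\mu\lesssim r\,\EE_B(\varphi).
\end{equation}

A \emph{test function} for $B=B(z_B,r)$, $z_B\in E$, is a Lipschitz function $\varphi$ with compact support in $B$ and $\int\varphi\,d\mu=0$. By \eqref{poinc}, $\|\varphi\|_{L^2(\mu)}^2\lesssim r\EE(\varphi)$. For a kernel $M$ and a disc $B'\supset2B$ define
\begin{equation}\label{pair}
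\begin{split}
\langle M,\varphi\rangle={}&\frac12\iint_{B'\times B'}M(z-w)(\varphi(z)-\varphi(w))\,d\mu(z)\,d\mu(w)\\
&+\int_{\C\setminus B'}\Big(\int M(z-w)\varphi(z)\,d\mu(z)\Big)d\mu(w).
\end{split}
\end{equation}
The expression in large brackets is $O(r\|\varphi\|_{L^1(\mu)}|w-z_B|^{-2})$. Hence \eqref{pair} converges, and it does not depend on $B'$. The \emph{oscillation coefficient} of $M$ is
$$
\Omega_M(z,r)=\sup\big\{r^{-1}|\langle M,\varphi\rangle|:\ \varphi\text{ is a test function for }B(z,r),\ \EE(\varphi)\le1\big\}.
$$
The Cauchy--Schwarz inequality gives $\Omega_M\lesssim1$, and clearly
\begin{equation}\label{mono}
\Omega_M(z,r)\le\frac{r'}{r}\,\Omega_M(z',r')\qquad\text{if }B(z,r)\subset B(z',r').
\end{equation}

\begin{lemma}\label{bessel}
Let $\mathcal B$ be a finite family of discs centred on $E$. Suppose that their radii $r_B$ are powers of $2$ and that the centres of the discs of radius $r$ are $r/2$-separated. If $\varphi^B$ is a test function for $B$ with $\EE(\varphi^B)\le1$, then
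$$
\Big\|\sum_Bc_B\varphi^B\Big\|^2_{L^2(\mu)}\lesssim\sum_Bc_B^2r_B,\qquad
\sum_B\frac1{r_B}\Big|\int b\,\varphi^B\,d\mu\Big|^2\lesssim\|b\|_{L^2(\mu)}^2 .
$$
\end{lemma}
\begin{proof}
Since $\varphi^P$ has mean zero, \eqref{poinc} on $P$ gives $|\int\varphi^B\varphi^Pd\mu|\lesssim r_P\EE_P(\varphi^B)^{1/2}$. Discs of equal radius have bounded overlap, so the sum of $\EE_P(\varphi^B)$ over them is $\lesssim1$. Thus the pairs with $r_P=2^{-m}r_B$, $m\ge0$, contribute to the square of the norm at most a constant times
$$
\sum_B|c_B|\Big(\sum_{\substack{P\cap B\ne\varnothing\\ r_P=2^{-m}r_B}}c_P^2r_P^2\Big)^{1/2}\lesssim2^{-m/2}\sum_Bc_B^2r_B .
$$
Summation over $m$ gives the first inequality. The second is its dual.
\end{proof}

The next lemma is a standard way of moving mass without losing boundedness. Let $F\ne\varnothing$ be closed and $\rho=\dist(\cdot,F)$. Partition $\C\setminus F$ into Whitney squares $W$ of side $\ell(W)$ with $10\diam W\le\dist(W,F)\le50\diam W$. Their doubles $2W$ have bounded overlap. Fix a Lipschitz function $\chi:[0,\infty)\to[0,1]$ equal to $0$ on $[0,\frac14]$ and to $1$ on $[\frac12,\infty)$, and put
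$$
D=\varepsilon+\rho(z)+\rho(w),\quad M_\varepsilon(z,w)=M(z-w)\chi\Big(\frac{|z-w|}{D}\Big),\quad\Pi_\varepsilon(z,w)=\frac{D}{(D+|z-w|)^2}.
$$
Then $M_\varepsilon$ is antisymmetric, it equals $M(z-w)$ when $|z-w|>\varepsilon+2\rho(z)$, and $|\nabla M_\varepsilon|\lesssim(D+|z-w|)^{-2}$. If $\sigma$ has linear growth, then $\Pi_\varepsilon$ defines a bounded operator on $L^2(\sigma)$, uniformly in $\varepsilon$. Indeed, $\Pi_\varepsilon$ is dominated by the sum of $(\varepsilon+\rho(z))/(\varepsilon+\rho(z)+|z-w|)^2$ and its transpose, and this kernel is controlled by the centred maximal operator.

\begin{lemma}\label{transfer}
Let $\sigma_1,\sigma_2$ have linear growth. Suppose that $\sigma_2\lesssim\sigma_1$ on $F$ and $\sigma_2(W)\lesssim\sigma_1(2W)$ for all $W$. If $T_M$ is $L^2(\sigma_1)$-bounded, then the operators with kernels $M_\varepsilon$ are bounded on $L^2(\sigma_2)$ uniformly in $\varepsilon$.
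\end{lemma}
\begin{proof}
The kernel $M_\varepsilon$ differs by $O(\Pi_\varepsilon)$ from $M(z-w)\mathbf 1_{\{|z-w|>\varepsilon+2\rho(z)\}}$. For measures of linear growth, the boundedness of $T_M$ implies that of $\sup_\varepsilon|T_{M,\varepsilon}f|$, by Cotlar's inequality \cite[Chapter 2]{T}. So $M_\varepsilon$ is bounded on $L^2(\sigma_1)$.

Define $Sf$ as follows: $Sf\,\sigma_1$ is obtained from $f\sigma_2$ by keeping the part on $F$ and spreading the mass $\int_Wf\,d\sigma_2$ over $2W$ proportionally to $\sigma_1$. The Cauchy--Schwarz inequality gives $\|Sf\|_{L^2(\sigma_1)}\lesssim\|f\|_{L^2(\sigma_2)}$. Each point $z$ is moved by at most $\rho(z)/5$, and this changes $M_\varepsilon$ by $O(\Pi_\varepsilon)$. Hence the bilinear forms of $M_\varepsilon$ on $(f\sigma_2,g\sigma_2)$ and on $(Sf\sigma_1,Sg\,\sigma_1)$ differ by $O(\iint\Pi_\varepsilon(z,w)|f(z)||g(w)|\,d\sigma_2\,d\sigma_2)$.
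\end{proof}

\begin{lemma}\label{carl}
Let $M$ be a kernel, $z_0\in E$ and $R\le\diam E$. Then
$$
\int_{B(z_0,R)}\int_{\rho(z)}^R\Omega_M(z,t)^2\,\frac{dt}t\,d\mu(z)\lesssim R
$$
in each of the following cases:
\begin{enumerate}
\item[(a)] $T_M$ is $L^2(\mu)$-bounded and $\rho\equiv0$;
\item[(b)] $\rho=\dist(\cdot,\Gamma)$, where $\Gamma$ is a rotated graph of a $1$-Lipschitz function.
\end{enumerate}
\end{lemma}
Here and below, $\int_\alpha^\beta dt/t$ is understood to be zero when $\alpha\ge\beta$.
\begin{proof}
In case (a) let $N_\varepsilon(z,w)=M(z-w)\mathbf 1_{\{|z-w|>\varepsilon\}}$. In case (b) let $N_\varepsilon=M_\varepsilon$, with $F=\Gamma$. We claim that $N_\varepsilon$ is uniformly bounded on $L^2(\mu)$ in case (b) too. Let $\sigma_1$ be length on the union of $\Gamma$ and the boundaries of the Whitney squares which meet $E$. All but a bounded number of these squares satisfy $\ell(W)\lesssim\mu(2W)$, so $\sigma_1$ is AD-regular. Any disc centred on its support contains a big piece of $\Gamma$ or of a side of a square. So $T_M$ is $L^2(\sigma_1)$-bounded by David's theorem, and Lemma~\ref{transfer} with $\sigma_2=\mu$ proves the claim.

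By \eqref{mono} and a choice of nets in $E$, it suffices to prove $\sum_Br_B^{-1}|\langle M,\varphi^B\rangle|^2\lesssim R$ for families as in Lemma~\ref{bessel} with $B\subset B(z_0,CR)$ and $\rho\lesssim r_B$ on $B$. Let $B'=B(z_0,10CR)$ and $b_\varepsilon(z)=\int_{B'}N_\varepsilon(z,w)\,d\mu(w)$, so that $\|b_\varepsilon\|^2_{L^2(\mu)}\lesssim R$. The kernels $N_\varepsilon$ and $M$ agree unless $|z-w|\le\varepsilon+2\min(\rho(z),\rho(w))$. By antisymmetry, \eqref{pair} and the Cauchy--Schwarz inequality,
$$
\Big|\langle M,\varphi^B\rangle-\int b_\varepsilon\varphi^B\,d\mu\Big|\lesssim\frac{r_B^2}R+\Big(\int_B(\varepsilon+\rho)\,d\mu\Big)^{1/2}.
$$
Apply Lemma~\ref{bessel} and let $\varepsilon\to0$. The error terms are harmless, because $\sum_Br_B^3/R^2\lesssim R$ and
$$
\sum_B\frac1{r_B}\int_B\rho\,d\mu\lesssim\int_{B'\cap\{\rho>0\}}\rho\sum_{j:\,2^j\gtrsim\rho}2^{-j}\,d\mu\lesssim R.\qedhere
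$$
\end{proof}

We now measure flatness. For $z\in E$ and $0<r\le\diam E$ let
$$
\|u\|_{z,r}^2=\int\frac{r\,u(w)^2}{(r+|w-z|)^4}\,d\mu(w),
$$
and define the \emph{height} and the \emph{excess} by
$$
h(z,r)=\min_{c}\|x-c\|_{z,r},\qquad e(z,r)=\min_{s,c}\|x-sy-c\|_{z,r}.
$$
Let $\ell_{z,r}(y)=s(z,r)y+c$ attain the second minimum. Both $h$ and $e$ are continuous, and $e\le h\lesssim1$. The norms, and therefore also $h$ and $e$, change by a bounded factor when $z$ moves by $O(r)$ and $r$ changes by a bounded factor. We refer to this as \emph{comparability}. In particular, $h(w,r)\le4h(z,r)$ if $|w-z|\le r$.

\begin{lemma}\label{regr}
There is $\eta_0>0$ such that, if $h=h(z,r)\le\eta_0$, then
\begin{enumerate}
\item[(i)] $|x(w)-x(z)|\le Ch^{2/3}r\le r/10$ for $w\in E$ with $|w-z|\le r$;
\item[(ii)] $|\ell'|+|\ell(y(z))|/r\lesssim\|\ell(y)\|_{z,r}$ for every affine function $\ell$;
\item[(iii)] $|s(z,r)|\lesssim h\lesssim|s(z,r)|+e(z,r)$.
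\end{enumerate}
\end{lemma}
\begin{proof}
Let $c$ attain the minimum in $h$. If $|w-z|\le r$ and $|x(w)-c|\ge\gamma r$ with $\gamma\le1$, then integration over $B(w,\gamma r/2)$ gives $h^2\gtrsim\gamma^3$. This proves (i).

By \eqref{AD} there is $w\in E$ with $r\lesssim|w-z|\le r$. For small $\eta_0$, (i) gives $|y(w)-y(z)|\gtrsim r$. Integration over two small discs centred at $z$ and $w$ gives (ii). Finally, (iii) follows from (ii), from $\|\ell_{z,r}(y)-c\|_{z,r}\le2h$, and from $\|y-y(z)\|_{z,r}\lesssim1$.
\end{proof}

For $u=x-sy-c$ we have
\begin{equation}\label{lin}
(K-sK^*)(z-w)=(u(z)-u(w))\,q(z-w).
\end{equation}
Since $q$ is positive, this gives an inequality of Caccioppoli type.

\begin{lemma}\label{cacc}
For $u=x-sy-c$, $z\in E$ and $r\le\diam E$,
$$
\EE_{B(z,r)}(u)\lesssim r^2\big(\|u\|_{z,r}^2+f^2\big),\qquad f:=\Omega_K(z,2r)+|s|\,\Omega_{K^*}(z,2r).
$$
\end{lemma}
\begin{proof}
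Let $z=0$ and $r=1$, and write $\|\cdot\|=\|\cdot\|_{0,1}$. Let $\psi$ be a Lipschitz cutoff equal to $1$ on $B(0,1)$ and supported in $B(0,3/2)$. Subtract a constant from $u$ to get $v$ with $\int v\psi^2d\mu=0$. Then $\|v\|\lesssim\|u\|$, and $\varphi=v\psi^2$ is a test function for $B(0,2)$. Put $B'=B(0,4)$ and $X=\EE_{B'}(v\psi)$, so that $\EE(\varphi)\lesssim X+\|v\|^2$. We have
$$
(v(z)-v(w))(\varphi(z)-\varphi(w))=\big((v\psi)(z)-(v\psi)(w)\big)^2-v(z)v(w)(\psi(z)-\psi(w))^2 .
$$
By \eqref{lin}, the first term in \eqref{pair} for $M=K-sK^*$ is therefore at least $cX-C\|v\|^2$. As $\varphi$ has mean zero, the second term is bounded in modulus by a constant times
$$
\int_{|w|\ge4}\Big(\frac{\|v\|^2}{|w|^2}+\frac{\|v\|\,|v(w)|}{|w|^3}\Big)d\mu(w)\lesssim\|v\|^2 .
$$
Hence $X\lesssim\|v\|^2+f\,(X+\|v\|^2)^{1/2}$, and so $X\lesssim\|u\|^2+f^2$.
\end{proof}

In the next lemma it is essential that the coefficient of $K^*$ carries the factor $h$.

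\begin{lemma}\label{decay}
There are $\theta\in(0,1)$, $\eta\in(0,\eta_0]$ and $A\ge20$, depending only on $K$ and $C_0$, with the following property. If $z\in E$, $Ar\le\diam E$ and $h(z,r)\le\eta$, then
$$
e(z,\theta r)\le\tfrac12e(z,r)+A^3\big(\Omega_K(z,Ar)+h(z,r)\,\Omega_{K^*}(z,Ar)\big).
$$
\end{lemma}
\begin{proof}
Fix a small $\theta$, to be specified at the end. Suppose that the claim fails with $\eta=1/j$ and $A=j$ for all large $j$. After translating and dilating, we have counterexamples $\mu_j$ with $z=0$, $r=1$ and $\diam\spt\mu_j\ge j$. Denote by $h_j,e_j,s_j,\ell_j$ the corresponding objects at $(0,1)$. By comparability $e(0,\theta)\lesssim_\theta e_j$. Therefore $e_j>0$ and
$$
\Omega_K(0,j)+h_j\Omega_{K^*}(0,j)\lesssim_\theta j^{-3}e_j .
$$
Since $e_j\le h_j$ and $|s_j|\lesssim h_j$, it follows from \eqref{mono} that, for every fixed $R$,
\begin{equation}\label{small}
\Omega_{K^*}(0,R)\to0,\qquad\frac{\Omega_K(0,R)+|s_j|\,\Omega_{K^*}(0,R)}{e_j}\to0 .
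\end{equation}
Passing to a subsequence, we may assume that $\mu_j\to\nu$ weakly. By Lemma~\ref{regr}(i) and comparability, $\nu$ lives on the imaginary axis. Thus $\nu=g(y)\,dy$, with $g$ bounded and $\nu(B(0,1))\gtrsim1$.

Let $\varphi\in C_c^\infty(\C)$ satisfy $\int\varphi\,d\nu=0$. Subtracting $o(1)$ times a fixed bump function, we obtain test functions $\varphi_j$ for $\mu_j$ which converge to $\varphi$.

\emph{Step 1: $g$ is constant.} In the expression \eqref{pair} for $\langle K^*,\varphi_j\rangle$, the first integrand is uniformly bounded, and it is continuous off the diagonal. The second term is uniformly small when $B'$ is large. So we can pass to the limit, and \eqref{small} gives $\langle K^*,\varphi\rangle=0$ for the measure $\nu$.

On the axis, $K^*(iy)=q(i)/y$. Hence the Hilbert transform of $g$, which is defined up to a constant, is constant a.e.\ on $\{g>0\}$. Therefore there is a holomorphic function $\Phi$ in the upper half-plane such that $\Im\Phi$ is the Poisson integral of $g$ and $\Re\Phi=0$ a.e.\ on $\{g>0\}$. The boundary values of $\Phi^2$ are real a.e. Transplanted to the unit disc, $\Phi$ has bounded imaginary part, so $\Phi\in H^2$ and $\Phi^2\in H^1$. Thus $\Phi^2$ is constant, and so is $g$.

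\emph{Step 2: the normalized deviations have an affine limit.} Put $u_j=(x-\ell_j(y))/e_j$, so that $\|u_j\|_{0,1}=1$ for $\mu_j$. By Lemma~\ref{cacc} and \eqref{small},
\begin{equation}\label{enb}
\limsup_j\EE_{B(0,R)}(u_j)<\infty\qquad\text{for every }R.
\end{equation}
Along a subsequence, $u_j\mu_j\to u\nu$ weakly, where $\int u(y)^2(1+|y|)^{-4}dy\lesssim1$.

By \eqref{small}, $e_j^{-1}\langle K-s_jK^*,\varphi_j\rangle\to0$. By \eqref{lin}, this number is given by \eqref{pair} with $(u_j(z)-u_j(w))q(z-w)$ in place of $M(z-w)$. Take $B'=B(0,R)$. The second term is $O(R^{-1/2})$ uniformly in $j$, by the estimate of the corresponding term in Lemma~\ref{cacc}. The pairs with $|z-w|\le\gamma$ contribute $O_R(\gamma^{1/2})$ to the first term, by \eqref{enb}. The rest is linear in $u_j$ and passes to the limit. Let $j\to\infty$, then $\gamma\to0$, then $R\to\infty$. We obtain
$$
\int u\,\Lambda\varphi\,dy=0,\qquad\text{where}\quad\Lambda\varphi(y)=\mathrm{p.v.}\!\int\frac{\varphi(y)-\varphi(y')}{(y-y')^2}\,dy' ,
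$$
for all $\varphi\in C_c^\infty(\mathbb R)$ with mean zero.

For Schwartz functions $\varphi$ with mean zero, $(1+|y|)^3|\Lambda\varphi|$ is bounded by a Schwartz seminorm of $\varphi$. Also $\int|u|(1+|y|)^{-3}dy<\infty$. So the identity extends to all such $\varphi$. Since $\Lambda$ has the Fourier multiplier $c|\xi|$, the Fourier transform of $u$ is supported at the origin, and $u$ is a polynomial. Its growth forces it to be affine, with coefficients bounded independently of $\theta$.

\emph{Step 3.} Regard $u$ as the function $u(y)$ on $\C$. Cover the segment $[-i,i]$ with bounded overlap by discs of radius $\gamma$ centred on it. The $\mu_j$-mean of $u_j-u$ on each of them tends to zero. By \eqref{poinc} and \eqref{enb},
$$
\limsup_j\int_{B(0,1)}(u_j-u)^2\,d\mu_j\lesssim\gamma .
$$
As $\gamma$ is arbitrary, this limit is zero. Consequently,
$$
\limsup_j\frac{e(0,\theta)^2}{e_j^2}\le\limsup_j\int_{|w|\ge1}\frac{\theta\,(u_j-u)^2}{(\theta+|w|)^4}\,d\mu_j(w)\le C\theta,
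$$
where $C$ does not depend on $\theta$. If $C\theta<1/4$, this contradicts $e(0,\theta)>e_j/2$.
\end{proof}

The last lemma says that a point from which one cannot move to the right is a point of vertical flatness.

\begin{lemma}\label{side}
For every $\varepsilon>0$ there are $L=2^N$ and $\vartheta>0$ with the following property. Let $z\in E$, $Lr\le\diam E$, and $\Omega_K(z,t)\le\vartheta$ for $r\le t\le Lr$. Then at least one of the following holds:
\begin{enumerate}
\item[(i)] there is $w\in E$ with $r\le|w-z|\le Lr$ and $x(w)-x(z)\ge\vartheta|w-z|$;
\item[(ii)] $h(z,t)\le\varepsilon$ for some $t\in[r,Lr]$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $z=0$ and suppose that (i) fails. Let $\varphi_t$ be a standard non-negative Lipschitz bump at scale $t$, supported in $B(0,t/2)$, with $\int\varphi_t\,d\mu=1$. Then $\varphi_t-\varphi_{2t}$ is a test function for $B(0,2t)$ with energy $O(t^{-2})$. Summing over $t=r,2r,\dots,Lr/2$, we get $|\langle K,\varphi_r-\varphi_{Lr}\rangle|\lesssim N\vartheta$.

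On the other hand, uniformly in large $R$,
$$
\frac12\iint_{B(0,R)^2}K(\zeta-w)(\varphi_t(\zeta)-\varphi_t(w))\,d\mu(\zeta)\,d\mu(w)=\int_{t\le|w|<R}K(-w)\,d\mu(w)+O(1).
$$
Indeed, the pairs in $B(0,t)^2$ give $O(1)$, and $K(\zeta-w)-K(-w)=O(t/|w|^2)$ for $|\zeta|\le t/2$, $|w|\ge t$. Thus on the annulus $U=\{r\le|w|<Lr\}$ we have $|\int_Uxq\,d\mu|\lesssim1+N\vartheta$. Since (i) fails, $|x|\le-x+2\vartheta|w|$ on $E\cap U$. Hence
$$
\int_U\frac{|x|}{|w|^2}\,d\mu\lesssim1+N\vartheta .
$$
By Fubini's theorem and the inequality $|x|\le|w|$,
$$
\int_r^{Lr}h(0,t)^2\,\frac{dt}t\le\int x^2\int_r^{Lr}\frac{dt}{(t+|w|)^4}\,d\mu\lesssim1+\int_U\frac{|x|}{|w|^2}\,d\mu .
$$
So $h(0,t)^2\lesssim1/N+\vartheta$ for some $t\in[r,Lr]$. Take $N$ large and $\vartheta$ small.
\end{proof}

\section{Examples}

\begin{example}
For $N\ge2$,
$$
\kappa_N(z)+t\kappa_1(z)=\big((\Re z/|z|)^{2N-2}+t\big)\frac{\Re z}{|z|^2}.
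$$
This kernel has one simple zero line exactly when $t\notin[-1,0]$. For $N=2$ our theorems add the interval $[-\sqrt2,-1)$ to Theorem~\ref{thA}, under their regularity assumptions. For large $N$, the interval omitted in \cite{C} has length comparable to $N^{3/2}$, while ours has length $1$.
\end{example}

\begin{example}
Let us see which kernels \eqref{form} have non-negative permutations. Write $K(z)=\phi(y/x)/x$, so that $\phi>0$. Take three non-collinear points with distinct abscissae $x_i$, and let $s_i$ be the slope of the side opposite to $z_i$. Then $s_i-s_j=-\Delta\cdot(x_i-x_j)$, where $\Delta$ is the second divided difference of the ordinates with respect to the abscissae. Therefore
$$
p_K(z_1,z_2,z_3)=\Delta^2\,\phi(s_1)\phi(s_2)\phi(s_3)\sum_{i=1}^3\frac{1/\phi(s_i)}{\prod_{j\ne i}(s_i-s_j)} .
$$
The sum is the second divided difference of $1/\phi$. So $p_K\ge0$ everywhere if and only if $1/\phi$ is convex. For $-k_t$ with $-2<t<-1$, convexity fails at $s=0$, and $p_K$ is negative even on nearly collinear triples. Theorems~\ref{th1} and~\ref{th2} put no restriction on the shape of $1/\phi$ on bounded intervals.
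\end{example}

\section{Proof of Theorems 1 and 2}

Fix $\theta,\eta,A$ from Lemma~\ref{decay}. In the two propositions below, $d:\C\to(0,\infty)$ is a $1$-Lipschitz function. It marks the scale down to which $K$ has small oscillation.

\begin{proposition}\label{pr1}
There is $\varepsilon>0$ with the following property. Let $B=B(z_0,r_0)$, where $z_0\in E$ and $Ar_0\le\diam E$. Suppose that $h(z_0,r_0)\le\varepsilon$ and
$$
\int_{d(z)}^{r_0}\Omega_K(z,At)^2\,\frac{dt}t\le\varepsilon^2\qquad\text{for all }z\in E\cap10B .
$$
Then there is a continuum $\Gamma\ni z_0$ with $\HH(\Gamma)\le4r_0$ such that
$$
\mu\{z\in B:\dist(z,\Gamma)\le d(z)\}\ge\tfrac12\mu(B).
$$
\end{proposition}
\begin{proof}
We may assume that $r_0=4$. By comparability, $h(z,t)\lesssim\varepsilon$ for $z\in E\cap10B$ and $\min(\theta,10^{-3})r_0\le t\le20r_0$. For such $z$ and for $\lambda\in[\varepsilon^{1/2},\eta]$, put
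$$
\tau_\lambda(z)=\sup\{t\le r_0:h(z,t)>\lambda\},\qquad\sup\varnothing=0 .
$$
If $\varepsilon$ is small, then $\tau_\lambda\le10^{-3}r_0$. Moreover, $\tau_\lambda$ is non-increasing in $\lambda$, and $h(z,\tau_\lambda(z))=\lambda$ whenever $\tau_\lambda(z)>0$.

\emph{Step 1: the graph.} Lemma~\ref{regr}(i) gives
\begin{equation}\label{cone}
|x(z)-x(w)|\le\tfrac1{10}|z-w|\qquad\text{if }z,w\in E\cap10B,\quad|z-w|\ge\tau_\eta(z).
\end{equation}
Define the $1$-Lipschitz function
$$
f(v)=\inf_{w\in E\cap10B}\big(x(w)+\tau_\eta(w)+|v-y(w)|\big),\qquad v\in\mathbb R.
$$
For $z,w\in E\cap10B$, either $|z-w|<\tau_\eta(w)$ or, by \eqref{cone}, $|x(z)-x(w)|\le|y(z)-y(w)|$. Hence
\begin{equation}\label{graph}
x(z)\le f(y(z))\le x(z)+\tau_\eta(z),\qquad z\in E\cap10B .
\end{equation}
Let $\Gamma$ be the part of the graph $x=f(y)$ over $|y-y(z_0)|\le r_0$, joined to $z_0$ by a horizontal segment. Its length is at most $4r_0$. It remains to show that $\tau_\eta\le d$ on half of $B$.

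\emph{Step 2: the choice of a threshold.} By \eqref{graph} and Lemma~\ref{carl}(b),
$$
\int_{10B}\int_{\tau_\eta(z)}^{r_0}\Omega_{K^*}(z,At)^2\,\frac{dt}t\,d\mu(z)\lesssim1 .
$$
Put
$$
I(\lambda)=\lambda^{-2}\int_{10B}\int_{\tau_\lambda(z)}^{r_0}h(z,t)^2\,\Omega_{K^*}(z,At)^2\,\frac{dt}t\,d\mu(z).
$$
In the domain of integration we have $h\le\lambda$ and $t\ge\tau_\eta(z)$. Since $\int_h^\infty h^2\lambda^{-3}d\lambda=\frac12$, Fubini's theorem gives $\int_{4\varepsilon^{1/2}}^\eta I(\lambda)\,d\lambda/\lambda\lesssim1$. So we can fix $\lambda\in[4\varepsilon^{1/2},\eta]$ with $I(\lambda)\lesssim1/\log(1/\varepsilon)$.

Let $\tau=\max(\tau_\lambda,d)$. For $\tau(z)\le t\le r_0$, Lemma~\ref{decay} yields
$$
e(z,\theta t)^2\le\tfrac12e(z,t)^2+C\,\Omega_K(z,At)^2+C\,h(z,t)^2\,\Omega_{K^*}(z,At)^2 .
$$
Integrate this against $dt/t$ and absorb the first term on the right. The scales $t\ge\theta r_0$ contribute $O(\varepsilon^2)$. After integration in $z$ we get
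\begin{equation}\label{J}
J:=\int_{10B}\int_{\tau(z)}^{r_0}e(z,t)^2\,\frac{dt}t\,d\mu(z)\lesssim\varepsilon^2+\frac{\lambda^2}{\log(1/\varepsilon)} .
\end{equation}

\emph{Step 3: the slope rarely reaches the threshold.} Let
$$
Z=\{z\in E\cap B:\tau_{\lambda/4}(z)>d(z)\}.
$$
We claim that
\begin{equation}\label{Z}
\lambda^2\mu(Z)\lesssim\varepsilon^2+J .
\end{equation}
By \eqref{J}, this gives $\mu(Z)\lesssim\varepsilon+1/\log(1/\varepsilon)$, which is less than $\mu(B)/2$ for small $\varepsilon$. Since $\tau_\eta\le\tau_{\lambda/4}\le d$ on $E\cap B\setminus Z$, the proposition follows from \eqref{Z}.

By the Vitali covering lemma there are finitely many points $z_k\in Z$ and integers $j_k\ge0$ such that:
\begin{itemize}
\item $\tau_{\lambda/4}(z_k)\le2^{-j_k}<2\tau_{\lambda/4}(z_k)$;
\item the discs $B(z_k,100\cdot2^{-j_k})$ are disjoint;
\item $\mu(Z)\lesssim\sum_k2^{-j_k}$.
\end{itemize}
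Write $y_k=y(z_k)$. By \eqref{cone}, for $k\ne k'$,
\begin{equation}\label{sep}
|y_k-y_{k'}|\ge\tfrac12|z_k-z_{k'}|\ge50\,(2^{-j_k}+2^{-j_{k'}}).
\end{equation}

Let $\psi_{i,m}(v)=\psi(2^iv-m)$, $m\in\mathbb Z$, be a smooth partition of unity on $\mathbb R$, with $\spt\psi\subset(-1,1)$. Call $(i,m)$, $i\ge0$, \emph{active} if there is $k$ with $j_k\ge i$ and $|y_k-m2^{-i}|\le4\cdot2^{-i}$. Choose one such $k=k(i,m)$ and put
$$
\ell_{i,m}=\ell_{z_k,2^{-i}},\qquad e_{i,m}=e(z_k,2^{-i}).
$$
If $(i,m)$ is active, $i\ge1$, and the supports of $\psi_{i,m}$ and $\psi_{i-1,m'}$ meet, then $(i-1,m')$ is active too. By \eqref{sep}, the two chosen points are at distance $O(2^{-i})$. By comparability and Lemma~\ref{regr}(ii),
\begin{equation}\label{close}
2^i|\ell_{i,m}-\ell_{i-1,m'}|+|\ell_{i,m}'-\ell_{i-1,m'}'|\lesssim e_{i,m}\qquad\text{on }\spt\psi_{i,m}.
\end{equation}
Let $c_0$ be the best constant in $h(z_0,r_0)$. For active indices define
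$$
g_{0,m}=\psi_{0,m}(\ell_{0,m}-c_0),\qquad g_{i,m}=\psi_{i,m}\sum_{m'}\psi_{i-1,m'}(\ell_{i,m}-\ell_{i-1,m'})\quad(i\ge1),
$$
and let $G$ be the sum of all these functions.

The derivative $g_{i,m}'$ has Lebesgue mean zero and is supported in an interval of radius $2^{-i}$. For $i\ge1$, \eqref{close} shows that its Lipschitz constant is $O(2^ie_{i,m})$. The boundedly many terms with $i=0$ have derivative $O(\varepsilon)$, by Lemma~\ref{regr}(ii). Lemma~\ref{bessel}, applied to Lebesgue measure on a line, gives
\begin{equation}\label{G}
\int|G'|^2\,dv\lesssim\varepsilon^2+\sum_{(i,m)\text{ active}}2^{-i}e_{i,m}^2 .
\end{equation}

Consider the disjoint intervals $I_k=\{v:|v-y_k|\le2^{-j_k}\}$. For $i\le j_k$, every $\psi_{i,m}$ which does not vanish on $I_k$ has an active index. For $i>j_k$, no such function has an active index, by \eqref{sep}. So the sum telescopes, and $G=\sum_m\psi_{j_k,m}\ell_{j_k,m}-c_0$ on $I_k$. Arguing as for \eqref{close}, we find
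$$
G'=s(z_k,2^{-j_k})+O\big(e(z_k,2^{-j_k})\big)\qquad\text{on }I_k .
$$
But $h(z_k,2^{-j_k})\approx\lambda$. By Lemma~\ref{regr}(iii), $\lambda\lesssim|G'|+e(z_k,2^{-j_k})$ on $I_k$. Squaring, integrating and using \eqref{G}, we obtain
$$
\lambda^2\sum_k2^{-j_k}\lesssim\varepsilon^2+\sum_{(i,m)\text{ active}}2^{-i}e_{i,m}^2 .
$$

To bound the last sum, let $k=k(i,m)$ and $w\in E\cap B(z_k,2^{-i})$. For $2^{-i}\le t\le r_0$ we have $h(w,t)\le4h(z_k,t)\le\lambda$. Also $d(w)\le d(z_k)+2^{-i}\le2^{1-i}$. Thus $\tau(w)\le2^{1-i}$, and $e_{i,m}\lesssim e(w,t)$ for $2^{1-i}\le t\le2^{2-i}$. For fixed $i$ the discs $B(z_{k(i,m)},2^{-i})$ have bounded overlap. Hence the sum is $\lesssim J$, and \eqref{Z} is proved.
\end{proof}

We now remove the flatness assumption.

\begin{proposition}\label{pr2}
There is $\delta>0$ with the following property. Let $B=B(z_0,r_0)$, where $z_0\in E$ and $Ar_0\le\diam E$. Suppose that
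$$
\int_{d(z)}^{r_0}\Omega_K(z,At)^2\,\frac{dt}t\le\delta\qquad\text{for all }z\in E\cap B .
$$
Then there is a continuum $\Gamma$ with $\HH(\Gamma)\lesssim r_0$ and $\mu\{z\in B:\dist(z,\Gamma)\le d(z)\}\gtrsim r_0$.
\end{proposition}
\begin{proof}
Take $\varepsilon$ from Proposition~\ref{pr1}, and then $L$ and $\vartheta$ from Lemma~\ref{side}. By \eqref{mono}, $\Omega_K(z,t)\lesssim\delta^{1/2}$ for $z\in E\cap B$ and $d(z)\le t\le r_0/2$. Choose $\delta\le\varepsilon^2$ so small that this bound is at most $\vartheta$. Put $r_1=r_0/100$ and
$$
m(z)=\max\{t\le r_1:\ t\le d(z)\ \text{ or }\ h(z,t)\le\varepsilon\}.
$$

We build a chain $z_0,z_1,\dots,z_n$ in $E$ and write $m_k=m(z_k)$. We stop at $z_k$ if $m_k\ge r_1/(2L)$ or $|z_k-z_0|\ge r_0/2$. Otherwise $d(z_k)\le m_k$, and $h(z_k,t)>\varepsilon$ for $2m_k\le t\le2Lm_k$. Then Lemma~\ref{side} provides $z_{k+1}\in E$ with
$$
2m_k\le|z_{k+1}-z_k|\le2Lm_k,\qquad x(z_{k+1})-x(z_k)\ge\vartheta|z_{k+1}-z_k| .
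$$
The chain stays in $B(z_0,r_0/2+r_1)$. It is finite, because $d$ is bounded below on $B$. The polygon $\Gamma_0$ through its points has length at most $r_0/\vartheta$. In particular, $\sum_{k\le n}m_k\lesssim r_0$.

Some of the discs $B_k=B(z_k,m_k)$ form a disjoint family whose radii have sum $\gtrsim r_0$. Indeed, if $m_n\ge r_1/(2L)$, we take $B_n$ alone. If not, the closed discs $\overline{2LB_k}$, $k<n$, cover $\Gamma_0$, which has diameter at least $r_0/2$, and the Vitali lemma applies.

Consider a disc $B_k$ of this family. If $m_k\le d(z_k)$, then $\dist(w,\Gamma_0)\le m_k/2\le d(w)$ for all $w\in\frac12B_k$. Otherwise $h(z_k,m_k)\le\varepsilon$. Since $10B_k\subset B$, Proposition~\ref{pr1} then gives a continuum $\Gamma_k\ni z_k$ of length at most $4m_k$, with $\dist(w,\Gamma_k)\le d(w)$ on half of $B_k$. The union $\Gamma$ of $\Gamma_0$ and these $\Gamma_k$ has the required properties.
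\end{proof}

To finish we use a system of David--Semmes cubes $Q$ on $E$. They have side lengths $\ell(Q)\in2^{\mathbb Z}$ and centres $z_Q$, with $E\cap B(z_Q,c_1\ell(Q))\subset Q\subset B(z_Q,C_1\ell(Q))$ and $c_1\le1$. Put
$$
\beta(Q)^2=\inf_{V\text{ a line}}\ \ell(Q)^{-3}\int_{B(z_Q,3C_1\ell(Q))}\dist(w,V)^2\,d\mu(w)\lesssim1.
$$
Numbers $b(Q)\ge0$ satisfy the \emph{Carleson condition} if $\sum_{Q\subset R}b(Q)\mu(Q)\lesssim\mu(R)$ for all cubes $R$. We need three known facts.
\begin{enumerate}
\item[(F1)] If $\beta(Q)^2$ satisfies the Carleson condition, then $\mu$ is uniformly rectifiable \cite{DS1}.
\item[(F2)] Suppose that there are $N,c>0$ such that $\mu\{z\in R:\sum_{z\in Q\subset R}b(Q)\le N\}\ge c\mu(R)$ for all $R$. Then $b$ satisfies the Carleson condition, with a constant depending only on $N$, $c$ and $C_0$ \cite[Lemma IV.1.12]{DS2}.
\item[(F3)] For a continuum $\Gamma$ we have $\sum_S\beta_\Gamma(3S)^2\ell(S)\lesssim\HH(\Gamma)$ \cite{J}. Here $S$ runs over dyadic squares, and $\beta_\Gamma(3S)\ell(S)$ is the width of the thinnest strip containing $\Gamma\cap3S$.
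\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{th1}]
If $\mu$ is uniformly rectifiable, then $T_K$ is bounded by David's theorem. Conversely, let $T_K$ be $L^2(\mu)$-bounded. We check the hypothesis of (F1). Since $\beta\lesssim1$, we may ignore a bounded number of generations and consider only cubes $R$ with $\ell(R)$ much smaller than $\diam E$. We may also restrict the sum to finitely many generations below $R$, as the bounds will not depend on their number.

Put $\omega(Q)=\Omega_K(z_Q,C_2\ell(Q))$, where $C_2$ is a large multiple of $A+C_1$. By Lemma~\ref{carl}(a) and \eqref{mono}, $\sum_{Q\subset R}\omega(Q)^2\mu(Q)\lesssim\mu(R)$.

Fix a small $\delta'>0$. For a cube $S$, let $\mathcal T(S)$ consist of the cubes $Q\subset S$ with $\sum_{Q\subset P\subset S}\omega(P)^2\le\delta'$. Call the maximal subcubes of $S$ outside $\mathcal T(S)$ \emph{terminal}. Start with $S=R$, and repeat the construction in each child of a terminal cube. This divides the subcubes of $R$ into trees $\mathcal T(S)$ and terminal cubes. The total measure of the terminal cubes is at most $\delta'^{-1}\sum_{Q\subset R}\omega(Q)^2\mu(Q)\lesssim\mu(R)$. Hence the total measure of the tops $S$ is $\lesssim\mu(R)$ as well. So it suffices to show, for each tree $\mathcal T=\mathcal T(S)$, that
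\begin{equation}\label{tree}
\sum_{Q\in\mathcal T}\beta(Q)^2\mu(Q)\lesssim\mu(S).
\end{equation}

Fix $Q\in\mathcal T$ and put
$$
r_0=c_1\ell(Q),\qquad d(z)=\min_{P\in\mathcal T,\ P\subset Q}\big(\ell(P)+\dist(z,P)\big).
$$
Let $z\in E$ and let $P$ attain this minimum. For $d(z)\le t\le r_0$, the ancestor $P_t$ of $P$ with $t/2<\ell(P_t)\le t$ belongs to $\mathcal T$. By \eqref{mono}, $\Omega_K(z,At)\lesssim\omega(P_t)$. So, for small $\delta'$, Proposition~\ref{pr2} applies to $B(z_Q,r_0)$. It gives a continuum $\Gamma$ with $\HH(\Gamma)\lesssim\ell(Q)$ and a set $Y\subset Q$ with $\mu(Y)\gtrsim\mu(Q)$, on which $\dist(\cdot,\Gamma)\le d$.

Let $\mathcal F$ be the family of cubes $P\in\mathcal T$, $P\subset Q$, which meet $Y$. For these cubes $\dist(P,\Gamma)\le\ell(P)$. Therefore
$$
\beta(P)^2\lesssim\beta_\Gamma(3S_P)^2+\ell(P)^{-3}\int_{B(z_P,3C_1\ell(P))}\dist(w,\Gamma)^2\,d\mu(w),
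$$
where $S_P$ is a dyadic square containing $z_P$ whose side is comparable to $\ell(P)$. Multiply by $\mu(P)$ and sum over $\mathcal F$. The first terms give $O(\ell(Q))$ by (F3). So do the second terms, because a point $w$ occurs only for $\ell(P)\gtrsim\dist(w,\Gamma)$, and boundedly often in each generation. Thus
$$
\int_Y\ \sum_{P\in\mathcal T,\ z\in P\subset Q}\beta(P)^2\,d\mu(z)\lesssim\mu(Q).
$$
By Chebyshev's inequality, the hypothesis of (F2) holds for $b=\beta^2\mathbf 1_{\mathcal T}$ on every cube of $\mathcal T$. It then holds on every cube, since any other cube either contains $S$ or contains no cube of $\mathcal T$. This proves \eqref{tree}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th2}]
Suppose that $E$ has a purely unrectifiable subset of positive length. The upper density of $E$ is finite a.e., and densities are preserved a.e.\ on passing to a measurable subset. So this subset contains compact sets $F\subset F_1\subset F_0$ of positive length with the following properties. The measure $\sigma=\HH\lfloor F_0$ has linear growth and, for $0<r\le10\diam F_0$,
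$$
\sigma(B(z,r))\gtrsim r\quad(z\in F_1),\qquad\sigma(F_1\cap B(z,r))\gtrsim r\quad(z\in F).
$$
Here the constants may depend on $E$. The operator $T_K$ is $L^2(\sigma)$-bounded.

For each Whitney square $W$ of $\C\setminus F$ which meets $F_1$, let $S_W$ be the vertical segment of length $\ell(W)/2$ centred at the centre of $W$. Put
$$
\nu=\sigma\lfloor F+\sum_W\HH\lfloor S_W .
$$
For these squares $\sigma(W)\lesssim\ell(W)\lesssim\sigma(2W)$. The second inequality shows that $\nu$ has linear growth. The first gives $\nu(B(z,r))\gtrsim\sigma(F_1\cap B(z,r/2))\gtrsim r$ for $z\in F$. A disc of radius $r$ centred on $S_W$ contains either a piece of $S_W$ of length $\gtrsim r$, or a disc of radius $r/2$ centred on $F$. Hence $\nu$ is AD-regular.

By Lemma~\ref{transfer}, the kernels $K_\varepsilon(z,w)$ define uniformly bounded operators on $L^2(\nu)$. If $z,w$ lie on the same segment, then $K(z-w)=0$. All other pairs in $\spt\nu$ satisfy $|z-w|\gtrsim\rho(z)+\rho(w)$. Consequently, on $\spt\nu\times\spt\nu$,
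$$
\big|K(z-w)\mathbf 1_{\{|z-w|>\varepsilon\}}-K_\varepsilon(z,w)\big|\lesssim\Pi_\varepsilon(z,w).
$$
So $T_K$ is $L^2(\nu)$-bounded. By Theorem~\ref{th1}, $\spt\nu$ lies in an AD-regular curve. Then $F$ is rectifiable, which is a contradiction.
\end{proof}

\section{Concluding remarks}

Theorems~\ref{th1} and~\ref{th2} extend at once to a complex or vector kernel, provided that some linear combination of its real components has one simple zero line. This covers $z/\|z\|^2$ for any smooth norm on the plane. It also covers the vector kernels of \cite[Section 6]{C} with $d=2$, $n=1$ and $t\notin[-1,0]$.

In the proof of Theorem~\ref{th1}, the boundedness of $T_K$ entered only through Lemma~\ref{carl}(a). So the Carleson estimate for $\Omega_K$ is by itself equivalent to uniform rectifiability.

Two cases are not settled here. The first is that of sets with zero lower density, about which we make no claim. The second is that of a single zero line of higher order, as for $\kappa_N+t\kappa_n$ with $n\ge2$. There the form \eqref{lin} degenerates along the zero line, and Lemma~\ref{decay} would have to be replaced by a statement about a non-linear equation.

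\end{document}
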